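\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Loc}{\mathrm{LOC}}
\newcommand{\ham}{\operatorname{ham}}
\newcommand{\nq}{\operatorname{neq}}
\newcommand{\topic}[1]{\bigskip\noindent\textbf{#1}}
\begin{document}
\title{How Far Does Bell's Theorem Reach?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We prove that deciding whether a density matrix shared by four parties has a
  local model for all measurements is NEXP-complete, even at inverse
  polynomial precision. In particular, no polynomial-time criterion for Bell
  locality exists. For two parties we prove that the problem is coNP-hard.
\end{abstract}

\textit{Some quantum states can be explained locally and some cannot. Telling
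  them apart is provably intractable.}

\bigskip

In 1964 John Bell showed that the predictions of quantum theory for a pair of
spins admit no local explanation. Nino Zangh\`\i\ and Roderich Tumulka put this
theorem at the center of their 2003 review of \textit{Quantum [Un]speakables}.
They also pointed out that a situation may look nonlocal in the textbook account
and yet be explicable locally, their example being one particle spread between
two cities. The review proves no theorem of its own, but these two observations
leave a definite question. Given a quantum state, can one tell whether Bell's
conclusion applies to it?

For pure states one can. Nicolas Gisin in 1991, and Sandu Popescu and Daniel
Rohrlich in 1992, showed that a pure state is local only if it is a product.
Mixed states are another matter. Reinhard Werner found in 1989 entangled states
with a local model for all projective measurements, and Jonathan Barrett
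extended this to general measurements in 2002. The 2014 survey by Augusiak,
Demianowicz and Ac\'in records how few such models were known. In 2016,
Cavalcanti, Guerini, Rabelo and Skrzypczyk, and independently Hirsch, Quintino,
V\'ertesi, Pusey and Brunner, gave general procedures for finding them, at a
cost that grows very rapidly with the dimension.

Several neighboring questions are known to be hard. Itamar Pitowsky proved in
1991 that deciding whether a table of probabilities is classical is NP-complete.
Babai, Fortnow and Lund proved in the same year that the classical value of a
succinctly described game is NEXP-hard to approximate. (NEXP is
nondeterministic exponential time.) Leonid Gurvits proved in 2003 that
recognizing separable states is NP-hard, and Sevag Gharibian extended this to
inverse polynomial precision in 2010. None of these results settles our
question. A table or a game comes with a fixed list of measurements, whereas a
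local state has to survive every measurement, and it need not be separable. We
know of no earlier hardness theorem for the locality of states.

A density matrix $\rho$ on $(\C^D)^{\otimes N}$ is \emph{local} if there are a
random variable $\lambda$ and response probabilities $P_j$ such that
\[
 \tr\bigl(\rho\, M^1_{a_1}\otimes\cdots\otimes M^N_{a_N}\bigr)
 =\int\prod_{j=1}^N P_j(a_j|M^j,\lambda)\,d\lambda
\]
for all measurements (POVMs) $M^1,\dots,M^N$ with finitely many outcomes. In the
problem $\Loc_N$ we are handed all entries of $\rho$, with rational real and
imaginary parts. We are promised that $\rho$ is either local or at trace
distance at least $1/D$ from every local state, and we are asked whether it is
local.

\begin{theorem}
For every fixed $N\ge4$, the problem $\Loc_N$ is NEXP-complete under
polynomial-time many-one reductions.
\end{theorem}

\begin{theorem}
For $N=2$ and $N=3$, the problem $\Loc_N$ is coNP-hard and lies in NEXP.
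\end{theorem}

By the time hierarchy theorems, NEXP is contained in neither NP nor coNP. So
Theorem 1 has consequences that need no unproved conjecture. No algorithm
recognizes the local states of four parties in time polynomial in the size of
the matrix. Nor can there always be a short, efficiently checkable proof that a
state is local, or that it is far from local. Separability at the same precision
does have such a proof, namely a rounded decomposition into product states.
Locality is therefore strictly harder than separability. The nonlocal states we
construct are exposed by projective yes--no measurements, so both hardness
results also hold if locality is demanded only for projective measurements.

Here is the plan. Alice and Bob hold systems of polynomial dimension, in which
exponentially many vectors stand for questions about a huge graph. Each has a
twin, whose role is to make all other vectors harmless. If the graph can be
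colored with three colors, a coloring supplies a local model for every
measurement. If it is far from colorable, a Bell inequality is violated.

Several ingredients are borrowed. The link between lossy local models and
combinatorial rectangles goes back to Serge Massar and was developed by
Laplante, Lerays and Roland. An extra level that absorbs unwanted outcomes was
used by Hirsch, Quintino, Bowles and Brunner. The matrix $(1-u\cdot v)^2$ comes
from Ronald de Wolf and from Fiorini, Massar, Pokutta, Tiwary and de Wolf.
Lemma 2 extends an induction of Volker Kaibel and Stefan Weltge, and its blank
entries resemble the anchors of Bavarian, Vidick and Yuen. Permuting colors at
random is the device of Goldreich, Micali and Wigderson. The one deep result that
we use without proof is the PCP theorem for NEXP, stated below.

\topic{From factorizations to states.}
A \emph{factorization of mass $w$} of a function $F$ of $N$ variables is a
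representation
\[
 F(\alpha_1,\dots,\alpha_N)=\int f_1^\lambda(\alpha_1)\cdots
 f_N^\lambda(\alpha_N)\,d\lambda
\]
with complex functions $|f_j^\lambda|\le1$ and a measure of total mass at most
$w$. If one exists we write $\|F\|_*\le w$. The factorization is \emph{positive}
if $0\le f_j^\lambda\le1$. Masses add under sums and multiply under products. We
need three facts about functions of two variables.

(F1) \emph{If $\|F\|_*\le\frac12$, then $1+\RE F$ has a positive factorization
of mass $4$.} For real $f,g\in[-1,1]$ we have
$1+fg=\frac12(1+f)(1+g)+\frac12(1-f)(1-g)$. For complex $f,g$, the function
$2+\RE(fg)$ is a sum of two such expressions. Integrate this against a measure
of mass $\frac12$.

(F2) \emph{For $s,t\in[0,1]$, the function $(s-t)^2$ has a positive
factorization of mass $2$.} Indeed, with brackets denoting indicators,
\[
 (s-t)^2=2\iint_{0<\sigma<\tau<1}
 \bigl([s>\tau][t\le\sigma]+[t>\tau][s\le\sigma]\bigr)\,d\sigma\,d\tau .
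\]

(F3) \emph{For $x,y\in\{0,1\}^n$, let $\ham$ be the Hamming distance and
$\nq=[x\ne y]$. Then $\nq$ and $\ham-\frac12\nq$ have positive factorizations of
masses $4$ and $8n$.} Choose $I\subseteq\{1,\dots,n\}$ uniformly. Put
$w_l=x_l\oplus y_l$, and let $p_l$ be the parity of the bits $w_i$ with $i\in I$
and $i\le l$. Each $w_l$ and each $p_l$ is the exclusive or of a bit depending on
$x$ and a bit depending on $y$, so it has a positive factorization of mass $2$.
Now average the identity
\[
 \ham-p_n=\sum_{l\notin I}w_l+2\sum_{l\in I}p_{l-1}w_l
\]
over $I$, and note that the average of $p_n$ is $\frac12\nq$.

We identify an operator $Q$ on $(\C^d)^{\otimes N}$ with the function
\[
 Q(\alpha_1,\dots,\alpha_N)=\langle\alpha_1\otimes\cdots\otimes\alpha_N|\,Q\,
 |\alpha_1\otimes\cdots\otimes\alpha_N\rangle .
\]
Factorizations of such functions always refer to unit vectors. Add one level to
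each $\C^d$. Let $E$ project onto the new level and $\Pi$ onto $\C^d$. Put
$\Lambda(X)=(X-\tr(X)E)/d$ and
\[
 \rho(Q,\Theta)=\frac{\Lambda^{\otimes N}(Q)+\Theta\,\Omega}{(3^N-2^N)\,\Theta},
 \qquad
 \Omega=\sum_{I\subsetneq\{1,\dots,N\}}\ \bigotimes_{j\in I}(\Pi/d+E)
 \bigotimes_{j\notin I}E .
\]

\begin{lemma}
Let $Q\ge0$ have operator norm at most $\Theta$. Then $\rho(Q,\Theta)$ is a
density matrix whose block on $(\C^d)^{\otimes N}$ is
$Q/((3^N-2^N)d^N\Theta)$. If $Q$ has a positive factorization of mass $\Theta$,
then $\rho(Q,\Theta)$ is local.
\end{lemma}

\begin{proof}
The trace is one, because $\tr\Lambda(X)=0$ and $\tr\Omega=3^N-2^N$. The operator
is block diagonal according to the set $I$ of parties found in $\C^d$. The block
with all parties is as stated. In any other block, $\Lambda^{\otimes N}(Q)$ is
$\pm d^{-N}$ times a partial trace of $Q$, of norm at most $d^{-|I|}\Theta$,
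while $\Omega\ge d^{-|I|}$. This proves positivity.

It suffices to simulate POVMs with elements $|\gamma_a\rangle\langle\gamma_a|$
of rank one. Write $\gamma_a=(\alpha_a,c_a)\in\C^d\oplus\C$, so that
$\sum_a\|\alpha_a\|^2=d$ and $\sum_a|c_a|^2=1$. For a function $f$ on the unit
sphere set
\[
 q_f(a)=\frac{\|\alpha_a\|^2}{d}f\Bigl(\frac{\alpha_a}{\|\alpha_a\|}\Bigr),
 \qquad
 P_f(a)=q_f(a)+|c_a|^2\Bigl(1-\sum_bq_f(b)\Bigr),
\]
with $q_f(a)=0$ if $\alpha_a=0$. If $0\le f\le1$, then $P_f$ is a probability
distribution. The difference $P_f-P_0$ is linear in $f$, and for
$f(\alpha)=\langle\alpha|X|\alpha\rangle$ it equals
$\langle\gamma_a|\Lambda(X)|\gamma_a\rangle$. Also,
$P_f+P_{1-f}=\langle\gamma_a|\Pi/d+E|\gamma_a\rangle$ and
$P_0=\langle\gamma_a|E|\gamma_a\rangle$.

Pad the factorization of $Q$ with zero terms to mass exactly $\Theta$. The Born
expression for $\Lambda^{\otimes N}(Q)+\Theta\Omega$ is then the integral over
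$\lambda$ of
\[
 \prod_j(P_{f_j^\lambda}-P_0)+\sum_{I\subsetneq\{1,\dots,N\}}\
 \prod_{j\in I}(P_{f_j^\lambda}+P_{1-f_j^\lambda})\prod_{j\notin I}P_0 .
\]
When the products are expanded, every negative term of the first one is
cancelled by a term of the sum. What remains is a combination of products of
response probabilities, with nonnegative coefficients that do not depend on the
measurements. This is a local model.
\end{proof}

\topic{A product inequality.}
The next lemma will supply our Bell inequalities. Let $X$ and $Y$ be finite sets,
each containing a blank symbol $\bot$. Let $Z\subseteq X\times Y$ contain
$(\bot,\bot)$, and suppose that $(a,b)\in Z$ implies
$\{a,\bot\}\times\{b,\bot\}\subseteq Z$. We write $|\nu|$ for the total mass of a
measure and $\mu^m$ for a product measure.

\begin{lemma}
Let $\mu$ be a measure on $Z$ and $\nu$ a measure on its complement. Suppose that
$\mu(Z\setminus\{(\bot,\bot)\})\le\theta$ and that
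\begin{equation}\label{base}
 \mu(S\times S')\le\theta+\nu(S\times S')
 \quad\text{whenever $\bot\in S\subseteq X$ and $\bot\in S'\subseteq Y$.}
\end{equation}
Then for each $m$ there is a measure $\nu_m$ on $X^m\times Y^m$ such that
\[
 \mu^m(f\otimes g)\le\theta^m+\nu_m(f\otimes g)
\]
for all $f:X^m\to[0,1]$ and $g:Y^m\to[0,1]$. Its mass is at most
$m|\nu|(4\theta)^{m-1}$. It is carried by pairs of strings that have one
coordinate in the support of $\nu$ and all the others in $Z$.
\end{lemma}

\begin{proof}
Let $\mu'$ be $\mu$ with the weight of $(\bot,\bot)$ reset so that
$|\mu'|=\theta$. For $f:X\to[0,1]$ put $f^*(a)=\max(f(a),f(\bot))$, and likewise
for $g$. We claim that
\[
 \mu(f\otimes g)\le\mu'(f^*\otimes g^*)+\nu(f\otimes g).
\]
For indicators of two sets that both contain $\bot$, this is \eqref{base}. For
other indicators the point $(\bot,\bot)$ does not contribute on the left, so the
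claim follows from $f\le f^*$ and $g\le g^*$. The general case follows by
integrating over level sets.

Now use induction, starting with $\nu_0=0$. Applying the claim to the last
coordinate gives
\[
 \mu^m(f\otimes g)\le\sum_{a,b}\mu'(a,b)\,\mu^{m-1}(f_a\otimes g_b)
 +(\mu^{m-1}\otimes\nu)(f\otimes g),
\]
where $f_a(u)=\max(f(u,a),f(u,\bot))$ and likewise for $g_b$. Apply the induction
hypothesis to $f_a\otimes g_b$, and in its error term bound each maximum by a
sum. We obtain the inequality with
\[
 \nu_m=\mu^{m-1}\otimes\nu+\nu_{m-1}\otimes\tilde\mu,\qquad
 \tilde\mu=\sum_{a,b}\mu'(a,b)(\delta_a+\delta_\bot)\otimes(\delta_b+\delta_\bot).
\]
The measure $\tilde\mu$ lives on $Z$ and has mass $4\theta$. Taking
$S=S'=\{\bot\}$ in \eqref{base} shows that $|\mu|\le2\theta$. The statements
about mass and support follow.
\end{proof}

\topic{A coloring problem.}
The PCP theorem for NEXP, a scaled-up form of the theorem of Arora, Lund,
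Motwani, Sudan and Szegedy, says the following. Every language in NEXP has a
polynomial-time verifier that uses a random string $r$ of polynomial length and
reads a constant number of bits of an exponentially long proof, at positions
determined by the input and $r$. For a yes-instance some proof is always
accepted. For a no-instance every proof is accepted with probability at most
$\frac12$.

Fix such a language and an instance. We apply to each test the standard reduction
from satisfiability to three-coloring, due to Garey, Johnson and Stockmeyer.
There is a triangle with vertices \emph{true}, \emph{false} and \emph{hub}, and
for each proof position a vertex adjacent to the hub. For each $r$ there is a
connected graph of bounded size that contains this triangle and the queried
vertices, its other vertices being private to $r$. A proper coloring of the
triangle and the queried vertices extends to this graph exactly when the
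verifier accepts, a position being read as $1$ if it has the color of
\emph{true}. Complete every edge to a triangle with a new private vertex, and
repeat triangles until each $r$ has the same constant number $\Gamma$ of them.

Thus each $r\in\{0,1\}^n$ determines, in polynomial time, a connected
\emph{family} of $\Gamma$ triangles containing the hub. Vertices have names in
$\{0,1\}^n$. Here $n$ is polynomial in the length of the instance, and by padding
we may take it larger than that length and than any given constant. Call a
triangle \emph{rainbow} if its vertices have three different colors. For a
yes-instance, some coloring makes all triangles rainbow. For a no-instance, every
coloring does so for at most half of the families.

An \emph{entry} of Alice is either $\bot$ or a triple $a=(r,j,\varphi)$, where
$\varphi$ is one of the six rainbow colorings of the $j$th triangle of family
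$r$. An entry of Bob is either $\bot$ or a pair $b=(y,c)$ of a name and a color.
Two nonblank entries are \emph{unrelated} if $y$ is not in Alice's triangle.
Otherwise they \emph{agree} if $\varphi(y)=c$ and \emph{conflict} if
$\varphi(y)\ne c$. Let $Z$ consist of the agreeing pairs and the pairs that
contain a blank.

Put $\eta=1/(18\Gamma)$. Draw $a=(r,j,\varphi)$, a vertex $y$ of its triangle and
a color $c$ uniformly, and define
\[
 \mu=5\,\delta_{(\bot,\bot)}+\mathrm{law}(a,\bot)+\mathrm{law}(\bot,(y,c))
 +(3+6\eta)\,\mathrm{law}\bigl(a,(y,\varphi(y))\bigr).
\]
Each $(r,j)$ has $36$ conflicting pairs. Let $\nu$ be six times the average over
$(r,j)$ of the counting measure on these pairs. Then $|\nu|=216$, $|\mu|\le11$,
and the mass of $\mu$ away from $(\bot,\bot)$ is at most $6$.

\begin{lemma}
(a) For a yes-instance there are random sets $S,S'$ of entries, both containing
$\bot$, with the following properties. Each nonblank entry lies in its set with
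probability $\frac13$. Each agreeing pair lies in $S\times S'$ with probability
$\frac19$. No conflicting pair ever lies in $S\times S'$.

(b) For a no-instance, \eqref{base} holds with $\theta=6$.
\end{lemma}

\begin{proof}
(a) With probability $\frac23$, permute the colors of a good coloring at random,
and let $S,S'$ consist of $\bot$ and the entries that match the result. With
probability $\frac29$, let $S$ be everything and $S'=\{\bot\}$. With probability
$\frac19$, do the reverse. The probabilities in question are
$\frac23\cdot\frac16+\frac29=\frac13$ for Alice,
$\frac23\cdot\frac13+\frac19=\frac13$ for Bob, and
$\frac23\cdot\frac16=\frac19$ for an agreeing pair.

(b) Give each vertex $y$ the list $L_y=\{c:(y,c)\in S'\}$. For the triangle
$(r,j)$, let $\Phi=\{\varphi:(r,j,\varphi)\in S\}$. Then $(\mu-\nu)(S\times S')$
is $5$ plus the average over $(r,j)$ of the score
\[
 \frac{|\Phi|}6+\frac{\sum_y|L_y|}9
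 +\frac{3+6\eta}{18}\,\#\{\text{agreeing pairs}\}
 -6\,\#\{\text{conflicting pairs}\},
\]
where $y$ ranges over the triangle and the pairs are counted in $S\times S'$.
Call the triangle \emph{colored} if its lists are three different singletons,
\emph{idle} if they are all empty or all full, and \emph{bad} otherwise. We claim
that the score is at most $1+\eta$, $1$ and $\frac89$, respectively.

If there is a conflict, the score is at most $0$. If $\Phi$ is empty, the score
is $\sum_y|L_y|/9$, and the claim is clear. In the remaining case every nonempty
list is a singleton that matches all of $\Phi$. If there are $0,1,2,3$ nonempty
lists, then $|\Phi|\le6,2,1,1$, and the score is at most
\[
 1,\qquad \tfrac79+\tfrac23\eta,\qquad \tfrac{13}{18}+\tfrac23\eta,\qquad 1+\eta,
\]
respectively. In the last case the triangle is colored. This proves the claim.

A family with a bad triangle has average score at most
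$1+\eta-1/(9\Gamma)=1-\eta$. Every other family is entirely colored or entirely
idle, since it is connected. If the hub's list is not a singleton, no family is
entirely colored, and the overall average is at most $1$. If it is a singleton,
no family is entirely idle. At most half are entirely colored, because the
singleton lists extend to a coloring of all vertices. The average is again at
most $1$.
\end{proof}

\topic{Strings of entries.}
We now take strings of $m\le n$ entries. The number $m$ will be chosen last, so
the following convention matters. By $\poly$ we mean a bound $n^C$ whose exponent
depends \emph{neither on $m$ nor on the instance}. We write $F\succeq F'$ if
$F-F'$ has a positive factorization of mass $\poly$.

Weight each pair of strings by $\frac13$ for every nonblank entry. The total
weighted mass of $\mu^m$ is
$(5+\frac13+\frac13+\frac{3+6\eta}9)^m=(6+\frac23\eta)^m$. Hence there are
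$k,k'\le m$ with the following property. Call Alice's string $u$ \emph{valid} if
it has exactly $k$ nonblank entries, and Bob's string $v$ valid if it has exactly
$k'$. Then, with $K=3^{k+k'}$,
\begin{equation}\label{valid}
 \mu^m(\text{$u$ and $v$ valid})\ge\frac{K\,(6+\frac23\eta)^m}{(m+1)^2}.
\end{equation}
We can find $k,k'$ efficiently by expanding the polynomial
$(5+x+y+(3+6\eta)xy)^m$. From now on $u$ and $v$ denote valid strings. The number
$K$ need not be $\poly$, and we shall keep track of it.

A \emph{feature} is a bit computed from one party's string by a circuit of size
$\poly$. Let $o_i(u,v)$ indicate that the $i$th entries are unrelated. We need a
conflict indicator $z_i$ that is a short sum of products of features. Alice's
three names are distinguished from one another by some two bit positions; take
the first such pair. Put $z_i=1$ if both $i$th entries are nonblank, Bob's name
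matches one of Alice's names in these two positions, and his color differs from
the one she assigns to that name. Put $z_i=0$ otherwise. When $o_i=0$, this is
the indicator of a conflict. Summing over the two positions, Bob's two bits and
his color expresses $z_i$ as a sum of at most $12n^2$ products of two features,
one for each party.

Define
\[
 A=1-\sum_iz_i,\qquad
 V=\sum_i[\text{$u_i,v_i$ nonblank}]\prod_{x}\ham(x,y_i)+\sum_{l<i}z_lz_i ,
\]
where $x$ runs over the three names in $u_i$, and $y_i$ is the name in $v_i$. The
function $V$ is a sum of $\poly$ products of two features. We have $V=0$ and
$A=1$ if all coordinates of $(u,v)$ lie in $Z$. We have $V=0$ and $A=0$ if one
coordinate is a conflict and the others lie in $Z$. By (F3), applied to the three
factors in turn, $o_i\succeq0$ and
\begin{equation}\label{V}
 V\succeq\frac18\sum_io_i+\sum_{l<i}z_lz_i .
\end{equation}

\begin{lemma}
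For a yes-instance there is a function $G(u,v)$ with a positive factorization of
mass $K$ such that both $A-G$ and $A^2-G$ have the form
\[
 \sum_io_iF_i+\sum_{l<i}z_lz_iF_{li},\qquad
 \|F_i\|_*,\ \|F_{li}\|_*\le K\cdot\poly .
\]
\end{lemma}

\begin{proof}
Take $S,S'$ from Lemma 3(a). Put $f(\bot)=f'(\bot)=1$, and for nonblank entries
put $f(a)=3[a\in S]$ and $f'(b)=3[b\in S']$. Let $g_i$ be the expectation of
$f(u_i)f'(v_i)$. Then $g_i=1-z_i$ whenever $o_i=0$.

Let $G_i=g_1\cdots g_i$, with $G_0=1$, and let $G=G_m$. Use independent copies of
$(S,S')$ for the coordinates. On valid strings Alice's factors multiply to at
most $3^k$ and Bob's to at most $3^{k'}$. So every $G_i$ has a positive
factorization of mass $K$.

Put $h_i=1-g_i$ and $w_i=h_i-z_i$. Then $w_i=o_iw_i$, and $h_i,w_i,z_i$ have
factorizations of mass $\poly$. Using $G_i=1-\sum_{l\le i}h_lG_{l-1}$ twice, we
get
\[
 G=1-\sum_ih_i+\sum_{l<i}h_lh_iG_{l-1},
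\]
and therefore
\[
 G-A=-\sum_iw_i+\sum_{l<i}(z_lz_i+w_lh_i+z_lw_i)\,G_{l-1}.
\]
This has the required form. So does $A^2-A=2\sum_{l<i}z_lz_i$.
\end{proof}

\topic{The quantum state.}
Give Alice's strings unique binary codes. Build a circuit of NAND gates, of size
$\poly$, that checks whether its input is the code of a valid string and computes
all of her features that occur in $A$ and $V$. Three bits satisfy
$x_3=\mathrm{NAND}(x_1,x_2)$ exactly when $x_1+x_2+2x_3-2$ is again a bit, which
we call the slack of the gate. Let $e_u\in\C^d$ have zeroth coordinate $1$,
followed by the values of all wires and slacks on input $u$.

The vectors $e_u$ are exactly the $0/1$ vectors with zeroth coordinate $1$ that
solve a system of homogeneous linear equations $\ell(\alpha)=0$. There is one
equation for each gate and one saying that the check succeeds. Each $\ell$ has an
integer coefficient vector of length less than $4$. Do the same for Bob,
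obtaining vectors $e'_v$. We may assume the same dimension $d\le\poly$ for both,
by adding coordinates together with equations that set them to zero.

For any such system of equations define
\begin{align*}
 W(\alpha,\alpha')&=\sum_{i\ge1}\bigl(|\alpha_i|^2|\alpha'_0-\alpha'_i|^2
 +|\alpha_0-\alpha_i|^2|\alpha'_i|^2\bigr)+\sum_\ell|\ell(\alpha)|^2|\alpha'_0|^2,\\
 t(\alpha)^2&=\sum_{i\ge1}\min\bigl(|\alpha_i|,|\alpha_0-\alpha_i|\bigr)^2
 +\sum_\ell|\ell(\alpha)|^2 .
\end{align*}
The function $W$ comes from a positive operator, and $W(e,e)=0$ for every $0/1$
solution $e$ with $e_0=1$.

\begin{lemma}
On unit vectors, $W\succeq\frac12t(\alpha)^2|\alpha'_0|^2$. Moreover, if
$t(\alpha)<1/(10\sqrt d)$, then there is a $0/1$ solution $e$ with $e_0=1$ such
that $\|\alpha-\alpha_0e\|\le t(\alpha)$, and $|\alpha_0|\ge1/(2\sqrt d)$. Both
statements remain true if the coordinates $\alpha_i,\alpha'_i$ are vectors and
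$|\cdot|$ is their norm.
\end{lemma}

\begin{proof}
In the $i$th term of $W$, replace both $|\alpha_i|^2$ and $|\alpha_0-\alpha_i|^2$
by their minimum. This removes two products of nonnegative functions of one
variable. Then use
\[
 |\alpha'_0-\alpha'_i|^2+|\alpha'_i|^2
 =\tfrac12|\alpha'_0|^2+\tfrac12|\alpha'_0-2\alpha'_i|^2 .
\]
This gives the first statement. For the second, choose $e_i\in\{0,1\}$ to
minimize $|\alpha_i-e_i\alpha_0|$. Then $\|\alpha-\alpha_0e\|\le t$, and so
$1\le\sqrt d\,|\alpha_0|+t$. Furthermore,
$|\alpha_0|\,|\ell(e)|\le|\ell(\alpha)|+4t\le5t<|\alpha_0|$. Since $\ell(e)$ is
an integer, it is zero.
\end{proof}

Every product of features in $A$ or $V$ has the form $(e_u)_p(e'_v)_q$. Replace
it by $\alpha_p\beta_q$ in $A$, and replace the constant $1$ by
$\alpha_0\beta_0$. This gives a bilinear form $\hat A(\alpha,\beta)$ with
$J\le\poly$ terms. In $V$, replace it by $|\alpha_p|^2|\beta_q|^2$, which gives
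$\hat V(\alpha,\beta)$. The four parties are Alice, her twin, Bob and his twin,
with variables $\alpha,\alpha',\beta,\beta'$. Set
\begin{align*}
 Q={}&W(\alpha,\alpha')\,\|\beta\|^2|\beta'_0|^2
 +\|\alpha\|^2|\alpha'_0|^2\,W(\beta,\beta')\\
 &+|\alpha'_0|^2|\beta'_0|^2\bigl(\hat V(\alpha,\beta)
 +\varepsilon|\hat A(\alpha,\beta)|^2\bigr),
\end{align*}
where the second $W$ uses Bob's equations. For rational
$\varepsilon\in(0,1]$, this is a positive rational matrix of norm at most
$\poly$.

\topic{The local model.}
We claim that $\varepsilon=1/(K\cdot\poly)$ can be chosen so that $Q\succeq0$ for
every yes-instance. By Lemma 5 it is enough to prove, for unit vectors
$\alpha,\beta$, that
\begin{equation}\label{goal}
 R+\varepsilon|\hat A|^2\succeq0,\qquad\text{where}\quad
 R=\tfrac12t(\alpha)^2+\tfrac12t(\beta)^2+\hat V .
\end{equation}
Put $\kappa=1/(32Jd)$, and call $\alpha$ \emph{near} if $t(\alpha)\le\kappa$. We
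write $\alpha=se_u+\xi$ as follows. If $\alpha$ is near, take $s=\alpha_0$ and
take $u$ from Lemma 5. Then $\|\xi\|\le\kappa$ and $|s|\ge1/(2\sqrt d)$. If
$\alpha$ is not near, take $s=0$ and any fixed valid $u$. In both cases
$\|\xi\|\le\min(1,t(\alpha)/\kappa)$. Write $\beta=s'e'_v+\zeta$ in the same way,
and put $\chi=|s|^2|s'|^2$. Through $u=u(\alpha)$ and $v=v(\beta)$, functions of
strings become functions of vectors, and their factorizations carry over.

First we bound $R$ from below. Let $H$ run over the functions
\[
 \|\xi\|^2,\quad\|\xi\|\|\zeta\|,\quad\|\zeta\|^2,\quad\chi o_i,\quad
 \chi z_lz_i\ \ (l<i).
\]
Each satisfies $H\succeq0$. By (F2),
\[
 \tfrac12t(\alpha)^2+\tfrac12t(\beta)^2
 \succeq\tfrac12\kappa^2\bigl(\|\xi\|^2+\|\zeta\|^2\bigr)
 \succeq\tfrac13\kappa^2\bigl(\|\xi\|^2+\|\xi\|\|\zeta\|+\|\zeta\|^2\bigr).
\]
Also $|\alpha_p|^2\ge\frac14|s|^2(e_u)_p$ for every $p$, because
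$\|\xi\|\le|s|/2$ when $\alpha$ is near. The same holds for $\beta$, so
$\hat V\succeq\chi V/16$. Together with \eqref{V}, this gives
\begin{equation}\label{reserve}
 R\succeq c\sum_HH,\qquad c=\kappa^2/3 .
\end{equation}

Next we expand $|\hat A|^2$. By bilinearity, $\hat A=ss'A(u,v)+Y$, where
\[
 Y=\hat A(\xi,\beta)+\hat A(se_u,\zeta)=\|\xi\|Y_1+\|\zeta\|Y_2,\qquad
 \|Y_1\|_*,\ \|Y_2\|_*\le J .
\]
Let $Y_0=Y/(ss')$ if both vectors are near, and $Y_0=0$ otherwise. Then
$\|Y_0\|_*\le4d\cdot2\kappa J=\frac14$. With $G$ from Lemma 4, we have the
identity
\[
 |\hat A|^2=\chi G\,(1+2\RE Y_0)+\chi(A^2-G)+2\chi(A-G)\RE Y_0+|Y|^2 .
\]
By (F1), the first term has a positive factorization of mass $4K$. By Lemma 4 and
the formula for $Y$, the other three add up to $\sum_HHF_H$, with real functions
$F_H$ satisfying $\|F_H\|_*\le K\cdot\poly$.

Choose $\varepsilon=1/(K\cdot\poly)$ so that $\|\varepsilon F_H/c\|_*\le\frac12$
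for all $H$. Then
\[
 R+\varepsilon|\hat A|^2=\Bigl(R-c\sum_HH\Bigr)
 +c\sum_HH\Bigl(1+\frac{\varepsilon F_H}{c}\Bigr)
 +\varepsilon\chi G\,(1+2\RE Y_0).
\]
By \eqref{reserve} and (F1), all three parts have positive factorizations of mass
$\poly$. This proves \eqref{goal}.

The polynomial bounds in this argument do not depend on the coloring, so the
reduction can fix them in advance. Let $\Theta\le\poly$ be an integer that bounds
both the norm of $Q$ and the mass just obtained. The reduction outputs
$\rho=\rho(Q,\Theta)$, which it can compute in polynomial time. By Lemma 1,
$\rho$ is local for every yes-instance.

\topic{The Bell inequality.}
Now take a no-instance. In setting $u$, Alice and her twin each test whether
their system is in the state $e_u/\|e_u\|$. In setting $v$, Bob and his twin do
the same with $e'_v$. Let $p(u,v)$ be the probability that all four tests
succeed, and put $p=0$ if either string is invalid.

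For a local state, $p$ is an average of products $f(u)g(v)$ with values in
$[0,1]$. Lemmas 2 and 3(b) therefore give the Bell inequality
\begin{equation}\label{bell}
 \mu^m(p)-\nu_m(p)\le6^m .
\end{equation}
For our state, $Q(e_u,e_u,e'_v,e'_v)=V(u,v)+\varepsilon A(u,v)^2$. On valid
strings this equals $0$ on the support of $\nu_m$ and $\varepsilon$ on the
support of $\mu^m$. In the latter case Lemma 1 gives
$p\ge\varepsilon/(65d^8\Theta)$. By \eqref{valid}, the left side of \eqref{bell}
is at least
\[
 \frac{\varepsilon K\,(6+\frac23\eta)^m}{65\,d^8\,\Theta\,(m+1)^2}
 \ge n^{-C}\bigl(6+\tfrac23\eta\bigr)^m .
\]
The factor $K$ has cancelled against $\varepsilon$, so $C$ does not depend on
$m$. Take the least $m$ with $(1+\eta/9)^m\ge2n^C$. Then $m=O(\log n)$, so that
$m\le n$ for large $n$, and the left side of \eqref{bell} is at least
$2\cdot6^m$.

The coefficients in \eqref{bell} have total absolute value at most
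$11^m+216\,m\,24^{m-1}\le10\,m\,24^m$. Hence $\rho$ is at trace distance at least
$1/(10\,m\,4^m)$ from every local state, and this is inverse polynomial in $n$.
Finally, enlarge the local dimension to some $D\ge10\,m\,4^m$ by adding unused
levels. If $N>4$, add parties in a fixed pure product state. Neither step affects
the local model or the Bell inequality. This proves the hardness in Theorem 1.

\topic{Two parties.}
Take a NAND circuit whose satisfiability is in question, and let $n$ bound its
size. As above, it gives equations $\ell$ in $d\le\poly$ coordinates that have a
$0/1$ solution with $e_0=1$ exactly when the circuit is satisfiable. Let Alice
and Bob each have the space $\C^d\otimes\C^{m+1}$, with $m\le n$, so that the
coordinates $\alpha_i,\beta_i$ are vectors in $\C^{m+1}$. Put
\[
 Q=W(\alpha,\beta)+\varepsilon|B(\alpha_0,\beta_0)|^2,\qquad
 B(x,y)=x_0y_0-\sum_{j=1}^mx_jy_j,
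\]
with $\varepsilon=1/(400\,d\,(m+1)^2)$.

Suppose that the circuit is unsatisfiable. By Lemma 5, $t(\alpha)^2\ge1/(100d)$
for every unit vector, so $W\succeq|\beta_0|^2/(200d)$. We can write
$|B(\alpha_0,\beta_0)|^2=|\beta_0|^2F$ with $F$ real and $\|F\|_*\le(m+1)^2$. Then
\[
 Q\succeq\frac{|\beta_0|^2}{200d}\,(1+200d\,\varepsilon F)\succeq0
\]
by (F1). So $\rho(Q,\Theta)$ is local for a suitable $\Theta\le\poly$, fixed in
advance.

Suppose instead that $e$ is a solution. For $u,v\in\{0,1\}^m$, let the parties
test for the directions $e\otimes(1,u)$ and $e\otimes(1,v)$. On these vectors
$Q=\varepsilon(1-u\cdot v)^2$. Apply Lemma 2 with $X=Y=\{0,1\}$, $\bot=0$ and
$\theta=2$. Here $\mu$ is the counting measure on $Z=\{(0,0),(0,1),(1,0)\}$, and
$\nu$ is the unit mass at $(1,1)$. Local states then obey
$\mu^m(p)-\nu_m(p)\le2^m$, where $p$ is the probability that both tests succeed.
Our state gives at least $3^m/\poly$. For a suitable $m=O(\log n)$ this is at
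least $2\cdot2^m$, and the distance from the local states is at least
$1/(2m4^m)$. Padding as before proves the hardness in Theorem 2.

\topic{The upper bound.}
It remains to show that $\Loc_N$ lies in NEXP for every fixed $N$. We follow the
idea of Cavalcanti \emph{et al.}\ and Hirsch \emph{et al.}\ that slightly noisy
measurements are mixtures of finitely many fixed ones. Put $\tau=1/(2ND)$ and
$\mathcal D(X)=(1-\tau)X+\tau\tr(X)\mathbf 1/D$. Take a set $\mathcal G$ of
nonzero vectors with rational real and imaginary parts, whose normalizations come
within $\tau/(4D)$ of every unit vector. A grid of size exponential in a
polynomial in $D$ will do.

For a unit vector $\alpha$, the operator
$M=\mathcal D(|\alpha\rangle\langle\alpha|)$ is a nonnegative combination of the
operators $|g\rangle\langle g|$ with $g\in\mathcal G$. Otherwise some Hermitian
$X$ of norm one would be nonnegative on $\mathcal G$ and satisfy $\tr(XM)<0$. But
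then $X\ge-\tau/(2D)$, so the largest eigenvalue of $X$ is $1$. Since
$M\ge\tau/D$, we would get $\tr(XM)\ge\tau/D-\tau/(2D)>0$.

Consequently, every POVM $\{\mathcal D(M_a)\}$ arises by random relabeling of
outcomes from a POVM $\{w_g|g\rangle\langle g|\}$. The admissible weights $w$
form a polytope whose vertices are rational and have at most $D^2$ nonzero
entries. There are exponentially many vertices, and they can be listed in
exponential time.

Our machine computes the table of probabilities of $\rho$ for these vertex
measurements. It guesses a list of deterministic local strategies, and checks by
linear programming that the table is a convex combination of them. By
Carath\'eodory's theorem, a list of exponential length suffices whenever $\rho$
is local. Conversely, if the machine accepts, then
$\mathcal D^{\otimes N}(\rho)$ is local. This state is within trace distance
$N\tau<1/D$ of $\rho$, so by the promise $\rho$ is local. Both theorems are now
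proved.

\bigskip

We have not determined the exact complexity for two or three parties. Our proof
of NEXP-hardness needs both twins, and for fewer parties we have only the bounds
of Theorem 2. Nor do we know whether the hardness persists at constant distance.
The theorems concern the worst case and a single copy of the state, and they
leave room for good criteria in special families. They do exclude a general one.
Bell showed that some quantum states have no local explanation, and from four
parties on there can be no efficient way of saying which.

\topic{Sources.} {\small
S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, M.~Szegedy, J.~ACM 45, 501 (1998); for
the NEXP form see S.~Arora, B.~Barak, \textit{Computational Complexity} (2009),
Chapter~11.
R.~Augusiak, M.~Demianowicz, A.~Ac\'in, arXiv:1405.7321.
L.~Babai, L.~Fortnow, C.~Lund, Comput.\ Complexity 1, 3 (1991).
J.~Barrett, Phys.\ Rev.~A 65, 042302 (2002).
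M.~Bavarian, T.~Vidick, H.~Yuen, arXiv:1509.07466.
J.~S.~Bell, Physics 1, 195 (1964).
D.~Cavalcanti, L.~Guerini, R.~Rabelo, P.~Skrzypczyk, arXiv:1512.00277.
S.~Fiorini, S.~Massar, S.~Pokutta, H.~R.~Tiwary, R.~de~Wolf, J.~ACM 62, 17
(2015).
M.~Garey, D.~Johnson, L.~Stockmeyer, Theor.\ Comput.\ Sci.\ 1, 237 (1976).
S.~Gharibian, arXiv:0810.4507.
N.~Gisin, Phys.\ Lett.~A 154, 201 (1991).
O.~Goldreich, S.~Micali, A.~Wigderson, J.~ACM 38 (1991).
L.~Gurvits, Proc.\ 35th STOC, 10 (2003).
F.~Hirsch, M.~T.~Quintino, J.~Bowles, N.~Brunner, Phys.\ Rev.\ Lett.\ 111, 160402
(2013).
F.~Hirsch, M.~T.~Quintino, T.~V\'ertesi, M.~F.~Pusey, N.~Brunner,
arXiv:1512.00262.
V.~Kaibel, S.~Weltge, arXiv:1307.3543.
S.~Laplante, V.~Lerays, J.~Roland, arXiv:1203.4155.
S.~Massar, arXiv:quant-ph/0109008.
I.~Pitowsky, Math.\ Programming 50, 395 (1991).
S.~Popescu, D.~Rohrlich, Phys.\ Lett.~A 166, 293 (1992).
R.~F.~Werner, Phys.\ Rev.~A 40, 4277 (1989).
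R.~de~Wolf, SIAM J.\ Comput.\ 32, 681 (2003).
N.~Zangh\`\i, R.~Tumulka, \textit{John Bell Across Space and Time} (2003).}

\end{document}
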